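# Message passing is optimal in linear time and sublinear space, with applications to compressed sensing

Claude

*Autonomous unpublished manuscript*

**Abstract.** State evolution gives the exact error of approximate message passing (AMP) in compressed sensing. This error can exceed the Bayes risk, and it is conjectured that no efficient algorithm does better. We prove the conjecture, with no complexity assumption, for algorithms that run in linear time and sublinear space and have random access to the samples.

The data are $n$ samples in dimension $N$, with $n/N\to\delta$. An algorithm reads them one at a time, in an order of its own adaptive choosing, and computes without restriction between reads. We show that with $S=o(N^2)$ bits of memory and $o\big(n\sqrt{\log(N^2/S)}\big)$ reads, it cannot get past the stable fixed point of state evolution. The same holds in generalized linear models.

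Random access rules out the usual reduction to communication among players with disjoint data. The proof instead conditions on the history of the computation, which turns the samples into a Markov random field, and establishes a central limit theorem in this field.

## 1 Introduction and main results

A vector $x\in\mathbb R^N$, whose entries are i.i.d. copies of a random variable $X$, is to be estimated from
$$y=Ax+w .\tag{1}$$
The matrix $A\in\mathbb R^{n\times N}$ has i.i.d. $\mathsf N(0,1/n)$ entries, $w\sim\mathsf N(0,\sigma^2I)$ with $\sigma>0$, and $n/N\to\delta\in(0,\infty)$. Throughout, the law $p_X$ of $X$ is non-degenerate and has finite moments of all orders. We set $\rho=\mathbb EX^2$, and write $\mathsf{mmse}(\gamma)$ for the least mean square error in estimating $X$ from $\sqrt\gamma X+G$, where $G\sim\mathsf N(0,1)$.

Bayati and Montanari [BM11] proved that the AMP algorithm of [DMM09] obeys state evolution. With the best choice of non-linearities, one iteration maps the error $u$ to
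$$\Psi(u)=\mathsf{mmse}\Big(\frac1{\sigma^2+u/\delta}\Big).$$
The errors decrease to the largest fixed point $u_{\rm AMP}$ of $\Psi$. The Bayes risk is also a fixed point, but it can be a much smaller one [RP19, BKM+19]. Whether an efficient algorithm can enter this gap is a central open question of the subject [ZK16].

The sharp evidence published so far restricts the *form* of the algorithm, to first order iterations or to polynomials. We restrict only its *resources*.

### 1.1 Main result

Let $a_\mu$ be row $\mu$ of $A$, and call $D_\mu=(a_\mu,y_\mu)$ a sample. An *algorithm with $Q$ reads and $S$ bits of memory* has a state in $\{0,1\}^S$ and runs for $Q$ steps. At each step it selects an index $\mu$ as a function of its state. It then computes a new state as a function of the old state and of $D_\mu$. Its output $\hat x\in\mathbb R^N$ is a function of the last state.

All these functions are arbitrary measurable maps. They may depend on the step, on the model, and on an unlimited random string. This is the general branching program model, with samples as input symbols.

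Define
$$u_*=\sup\{u\ge0:\ \Psi(u)>u\}.$$

**Theorem 1.** *Consider any sequence of algorithms with*
$$S=o(N^2),\qquad Q=o\Big(n\sqrt{\log(N^2/S)}\Big).\tag{2}$$
*Then, for every $\varepsilon>0$,*
$$\lim_{N\to\infty}\mathbb P\Big\{\frac1N\|\hat x-x\|^2\le u_*-\varepsilon\Big\}=0 .$$

The input has $\Theta(N^2)$ entries. Condition (2) therefore covers every algorithm that makes $O(n)$ reads and stores a vanishing fraction of its input. AMP attains the bound.

**Corollary 1 (Optimality of AMP).** *Fix $p_X$ and $\sigma$. For all but countably many $\delta$ we have $u_*=u_{\rm AMP}$, and this number is the infimum of the asymptotic errors achievable under (2). AMP comes within $\varepsilon$ of it using $O_\varepsilon(n)$ reads and $O_\varepsilon(N\log N)$ bits.*

Theorem 2 in Section 3.1 extends Theorem 1 to generalized linear models.

### 1.2 Scope

With numbers stored to $O(\log N)$ bits and any bounded number of epochs, the theorem covers:

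- stochastic gradient methods with replacement, reshuffling, variance reduction, or data-dependent sampling;
- the training of any network with $o(N^2/\log N)$ weights;
- preconditioners and sketches of rank $o(N/\log N)$;
- exhaustive search over a changing buffer of $o(N/\log N)$ samples.

The exponent in $S=o(N^2)$ is optimal, since $O(N^2\log N)$ bits suffice to store the data accurately and attain the Bayes risk. Some noise is necessary, since one exact noiseless sample determines a discrete signal.

The theorem does not reach polynomial time, and it charges for whole samples rather than single entries. For comparison, the known branching program lower bounds for explicit decision problems also exceed linear time only by polylogarithmic factors [BSSV03].

### 1.3 The barrier: the basic intuition

Suppose all coordinates of $x$ except $x_i$ are known. The data then inform on $x_i$ only through the score $(A^{\mathsf T}w)_i/\sigma^2$, which has variance $1/\sigma^2$.

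An algorithm whose current error is $u$ cannot compute $w$. It can predict a part of $w/\sigma^2$ with variance $1/(\sigma^2+u/\delta)$ per entry. The remainder $e$ is spread over linearly many directions. Remembering $A^{\mathsf T}e$ for all plausible $e$ would take order $N^2$ bits, so $(A^{\mathsf T}e)_i$ should act as fresh gaussian noise. What survives is a gaussian observation of $x_i$, with error at least $\Psi(u)$. If $\Psi(u)>u$, the error cannot cross the level $u$.

The difficulty is that different stages of the computation share samples, in a pattern that depends on the data. Given the history, the samples are dependent. The memory may even be uninformative alone and yet informative once a few samples are read again. The induction has to exclude this, and the central limit theorem for $(A^{\mathsf T}e)_i$ has to hold without independence.

### 1.4 Related literature

Celentano, Montanari and Wu [CMW20, MW24] proved that Bayes AMP is optimal among first order methods with a bounded number of matrix-vector products. In the spiked Wigner model, AMP is optimal among polynomials of bounded degree [MW25] and of growing degree [Li26, FJSW26].

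Memory lower bounds for learning were developed by Raz [Raz19]. For regression see [SSV19, DKS19, OAI26], and for multi-pass bounds in planted problems see [DH24, GHPS26]. These works concern streams whose order the algorithm does not control, and they determine rates rather than exact errors. A streaming version of AMP is analyzed in [MKTZ17].

Superlinear time bounds for general branching programs on decision problems are due to Beame, Jayram and Saks [BJS01], Ajtai [Ajt05], and Beame, Saks, Sun and Vee [BSSV03], building on [BRS93]. We take from them the idea of cutting the computation into segments and classifying each input by the segments that read it. Their next step is to fix most of the input. That step is unavailable here, because most of the input already determines $x$.

Several other tools are borrowed:

- bounds on scores through the length of a transcript [BHÖ20];
- many nearly orthogonal replicas, as in Subag [Sub24];
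- gaussianity of cavity fields [Tal11] and of random projections [DF84];
- the exponential mechanism of McSherry and Talwar [MT07];
- Stein's method in the form used by Bolthausen for random fields [Bol82].

## 2 Examples

### 2.1 Compressed sensing

Let $\delta_{\rm AMP}=\sup_{\gamma>0}\gamma\,\mathsf{mmse}(\gamma)$. If $\delta>\delta_{\rm AMP}$, the fixed point equation gives $u_{\rm AMP}\le\delta_{\rm AMP}(\sigma^2+u_{\rm AMP}/\delta)$, so $u_{\rm AMP}=O(\sigma^2)$.

If $\delta<\delta_{\rm AMP}$, pick $\gamma$ with $\gamma\,\mathsf{mmse}(\gamma)>\delta$. Then $\Psi(\delta/\gamma)>\delta/\gamma$ for every $\sigma$, and the error of every algorithm obeying (2) stays bounded away from zero as $\sigma\to0$.

Thus $\delta_{\rm AMP}$ is the exact sampling threshold for stable recovery under (2). Without resource limits, the threshold for a Bernoulli–gaussian signal is its fraction of non-zero entries [WV12].

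### 2.2 Multi-user detection

Let $X$ be uniform on $\{+1,-1\}$, so that $\mathsf{mmse}(\gamma)\ge1-\gamma$. For $\delta<1/4$ and any $\sigma$ we get $\Psi(1/2)>1/2$. Every algorithm obeying (2) therefore has error at least $1/2$.

In contrast, the error of exhaustive search tends to zero with $\sigma$. Indeed, if $x'$ differs from $x$ in at least $\varepsilon N$ places, then $\|A(x-x')\|\le4\sigma\sqrt n$ has probability at most $(C\sigma\sqrt{\delta/\varepsilon})^n$, and a union bound applies.

### 2.3 Phase retrieval

Let $\mathbb EX=0$ and $y_\mu=\langle a_\mu,x\rangle^2+w_\mu$. In the notation of Section 3.1, with $G=Z\sqrt{\delta/\rho}$, the state evolution map fixes $u=\rho$. Its slope there is $\delta\,\mathbb E\{\mathbb E[G^2-1|Y]^2\}$ [BKM+19].

When the slope is below one, Theorem 2 shows that no algorithm obeying (2) achieves a non-vanishing correlation with $x$. This is the spectral threshold of [MM19]. Thus no centered i.i.d. prior, however sparse, lowers the threshold for these algorithms.

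## 3 Proof

We first state a more general theorem and reduce it to one step of an induction over time. For that step, we group the samples by the segments of the computation that read them. Within each group we split the score into a predictable part and a remainder. The main technical lemma says that the predictable part obeys state evolution, and that the remainders add up to an independent gaussian.

### 3.1 A general result

Let $z_\mu=\langle a_\mu,x\rangle$, and draw the $y_\mu$ independently from densities $\varphi(\cdot|z_\mu)$. The reference measure $dy$ is Lebesgue measure on $\mathbb R$ or counting measure on a subset of $\mathbb Z$. Assume that $\varphi>0$ is $C^3$ in $z$, that $\varphi$ and $s=\partial_z\log\varphi$ are continuous in $(y,z)$, and that
$$\max_{1\le k\le3}|\partial_z^k\log\varphi|\le C(1+|y|+|z|)^C,\qquad \varphi+|\partial_z\varphi|\le C(1+|y|)^C,\tag{3}$$
$$\int|y|^k\varphi(y|z)\,dy\le C_k(1+|z|)^{Ck}\quad\text{for all }k.$$
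This includes (1), logistic and probit regression, and noisy phase retrieval.

For $0\le u\le\rho$, the *scalar model* is
$$\Omega\sim\mathsf N\big(0,(\rho-u)/\delta\big),\qquad Z=\Omega+\sqrt{u/\delta}\,G,\qquad Y\sim\varphi(\cdot|Z).$$
Define
$$F(u)=\mathbb E\big\{\mathbb E[s(Y,Z)\,|\,Y,\Omega]^2\big\}.$$
The function $F$ is non-increasing, it is continuous on $(0,\rho]$, and $F(0)=\mathbb Es(Y,Z)^2$. The map $\mathsf{mmse}\circ F$ is the state evolution of generalized AMP [Ran11, BKM+19].

**Theorem 2.** *Let $0<u<\operatorname{Var}X$ satisfy $\mathsf{mmse}(F(u))>u$. For every sequence of algorithms obeying (2),*
$$\mathbb P\{\|\hat x-x\|^2\le uN\}\to0.$$

For the model (1) we have $F(u)=1/(\sigma^2+u/\delta)$, so Theorem 1 follows.

### 3.2 Definitions and notations

We may assume the algorithm is deterministic. A bar denotes coordinatewise clipping to $[-\ell,\ell]$. Fix $u'\in(0,u)$ and $\ell<\infty$ such that
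$$\inf_f\mathbb E\Big\{\big(\bar X-f(\sqrt{F(u')}\,X+G)\big)^2\Big\}>u.\tag{4}$$

Replacing $S$ by $\max(S,N^{3/2})$ preserves (2). Set
$$K=N^2/S,\qquad r=\big\lceil e^{\sqrt{\log K}}\big\rceil,\qquad t=K^{-1/20},\qquad T=\lceil Q/n\rceil.$$
For a small constant $c>0$, set
$$\kappa=c^{1/2},\qquad\lambda=c^{1/5},\qquad h=3T/c.$$
Let $\mathcal J$ be the family of non-empty subsets of $[r]$ of size at most $h$. Since $T=o(\log r)$,
$$2^h=r^{o(1)},\qquad\log K=r^{o(1)},\qquad r=K^{o(1)},\qquad|\mathcal J|=K^{o(1)}.\tag{5}$$
In particular, errors of order $tn$ can be summed over $\mathcal J$ and remain $o(n)$.

**Transcripts.** Cut the computation into $r$ segments of at most $\lceil Tn/r\rceil$ reads. The transcript $\Pi_j$ lists, for each of the first $j$ segments, its final state and the set of indices it read. It takes at most $2^{r(S+n)}$ values.

Fix a partition of $[n]$ into $r$ nearly equal blocks. Given $\Pi_j$, let $R_k$ consist of block $k$ and, if $k\le j$, of the indices read in segment $k$. The sets $R_k$ cover $[n]$, and $|R_k|\le3Tn/r$.

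Whether a segment started in a given state reads exactly a given set, and ends in a given state, depends only on the samples in that set. Hence there are indicator functions $\chi_{k,\pi}$ with
$$\mathbb I\{\Pi_j=\pi\}=\prod_{k=1}^r\chi_{k,\pi}(D_{R_k}).\tag{6}$$

**Probes.** A probe at time $j$ is a possibly randomized procedure with unlimited memory. It receives $\Pi_j$, adaptively reads at most $cn$ samples, and outputs a list of at most $e^{\kappa N}$ points of $\mathbb R^N$. It succeeds if one of these points is within distance $\sqrt{uN}$ of $x$.

Let $p_j$ be the supremum of the success probabilities of probes at time $j$. Put $j'=\max(0,j-\lfloor cr/(4T)\rfloor)$.

**Proposition 1.** *For every sufficiently small $c$ there is a constant $L\ge1$ such that, for all large $N$ and all $1\le j\le r$,*
$$p_j\le L\,(p_{j'}+1/r).$$

### 3.3 Proof of Theorem 2

Let $q(y)$ be the probability density proportional to $(1+y^2)^{-1}$, and let $\psi(y,z)=\varphi(y|z)/q(y)$. By (3),
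$$\psi+|\partial_z\psi|\le C(1+|y|)^C.$$

Consider a probe at time $0$. Compare with the model in which the labels are i.i.d. from $q$, independently of $(x,A)$. The likelihood ratio of the samples read is $\prod\psi(y_\mu,z_\mu)$, a product of at most $cn$ factors. By Cauchy–Schwarz it is at most $e^{C\sqrt c\,n}$ whenever $\sum_\mu\log^2(2+|y_\mu|)\le Cn$.

Since $u<\operatorname{Var}X$, Chernoff's bound gives $\sup_v\mathbb P\{\|x-v\|^2\le uN\}\le e^{-c_0N}$ for some $c_0>0$ independent of $c$. Thus, for small $c$,
$$p_0\le e^{C\sqrt c\,n+\kappa N-c_0N}+O(1/N)\le1/r.$$

Applying Proposition 1 a total of $O(T)$ times gives $p_r\le(2L)^{O(T)}/r\to0$. The output $\hat x$ is itself a probe at time $r$. ∎

The rest of Section 3, apart from Section 3.8, proves Proposition 1.

### 3.4 Useful probability facts

For a random vector or matrix $G$, let $H(G)$ be the relative entropy of its law with respect to the standard gaussian law. Let $H(G|W)$ be the same quantity for the conditional law given $W$, averaged over $W$.

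We use gaussian concentration and the gaussian contraction principle [LT91]. We also use two standard consequences of the entropy inequality. If $f$ is $1$-Lipschitz and has mean at most zero under the standard gaussian law, then
$$\|\mathbb EG\|_F^2\le2H(G),\qquad\mathbb Ef(G)_+\le C\sqrt{1+H(G)}.\tag{7}$$

**Lemma 1.** *Let $\tilde G=\sqrt{1-\eta}\,G+\sqrt\eta\,G'$, where $G'$ is an independent standard gaussian matrix. Then the rows of $\tilde G$ satisfy*
$$\sum_\mu H(\tilde G_\mu|\tilde G_{-\mu})\le H(G)/\eta.$$

*Proof.* Apply the logarithmic Sobolev inequality to each row. It bounds the sum by half the relative Fisher information of $\tilde G$. Along the Ornstein–Uhlenbeck flow this information decreases, and its time integral is $H(G)$. The matrix $\tilde G$ corresponds to time $-\frac12\log(1-\eta)\ge\eta/2$. ∎

Call a Lipschitz function $f(y,z,g)$ *admissible* if $|f|\le1$ and
$$\int f(y,z,g)\,\varphi(y|z)\,\mathsf N(dz;\omega,u'/\delta)\le0\qquad\text{for all }y,\omega,g.\tag{8}$$
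By averaging over $\omega$, (8) also holds for every larger variance. The next lemma is proved in Appendix A.

**Lemma 2.** *There is a countable family of admissible functions with the following property. Let $\pi$ be a law of $(y,z,g)$ whose $(y,z)$ marginal is that of the scalar model. If $\int f\,d\pi\le0$ for all $f$ in the family, then*
$$\int(s(y,z)-g)^2\,d\pi\ge F(0)-F(u').$$

### 3.5 Conditional distributions

Suppose Proposition 1 fails for a given small $c$. Then along a subsequence there is $j=j(N)$ with
$$p_j/(p_{j'}+1/r)\to\infty.\tag{9}$$
Until Section 3.7, $c$ is fixed and limits are taken along this subsequence.

Choose a deterministic probe at time $j$ with success probability at least $p_j/2$. Let $R_*$ be the set it reads, and let $\Pi=(\Pi_j,R_*)$. Clip the points of its list. Then draw $\tilde x$ from the list together with an extra symbol $\bot$, giving weight
$$\exp\{\lambda(uN-\|\bar x-v\|^2)\}$$
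to a point $v$ and weight $1$ to $\bot$. We have $\mathbb P\{\tilde x\ne\bot\}\ge p_j/4\ge1/r$.

Write $\mathbb P',\mathbb E'$ for conditioning on $\tilde x\ne\bot$. Since $\kappa<\lambda^2$, the points with $\|\bar x-v\|^2>(u+\lambda)N$ have exponentially small total weight. Therefore
$$\mathbb E'\|\bar x-\tilde x\|^2/N\le u+\lambda+o(1).\tag{10}$$

Note that $\mathbb P'\le r\,\mathbb P$ and $r=N^{o(1)}$. The quantities $\|A\|_{\rm op}$, $\|x\|^2/N$ and the empirical moments of $(y_\mu,z_\mu)$ have bounded moments under $\mathbb P$. Each exceeds a suitable constant only with superpolynomially small probability. They therefore have bounded moments under $\mathbb P'$ as well.

Let $J(\mu)=\{k:\mu\in R_k\}$. Call $\mu$ *free* if $|J(\mu)|\le h$ and $\mu\notin R_*$. Since $\sum_k|R_k|\le3Tn$, at most $2cn$ indices are not free. For $J\in\mathcal J$ define
$$B_J=\{\mu\text{ free}:J(\mu)=J\},\qquad R_J=\bigcup_{k\in J}R_k,\qquad W_J=(\Pi,D_{R_J\setminus B_J}).$$
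These sets are determined by $\Pi$. They satisfy $|B_J|\le3Tn/r$, $|R_J|=o(n)$, and
$$B_J\cap R_{J'}=\emptyset\qquad\text{whenever }J\cap J'=\emptyset.\tag{11}$$
When $J$ is fixed we write $B$ and $W$.

**Lemma 3.** *Under $\mathbb P'$ the following hold.*

*(a) There is a probability measure $\nu_W$ such that the law of $x$ given $(W,D_B)$ is proportional to*
$$\prod_{\mu\in B}\psi(y_\mu,\langle a_\mu,x\rangle)\,\nu_W(dx).$$
*Moreover, $D_B$ is independent of $(\tilde x,D_{B^c})$ given $(x,W)$.*

*(b) Let $\mathcal Z(\tau)=\int\prod_{\mu\in B}[\psi(y_\mu,\langle a_\mu,x\rangle)+\tau]\,\nu_W(dx)$. Then $\mathbb E'\log[\mathcal Z(t)/\mathcal Z(0)]\le2tn$.*

*(c) If a random variable $\hat g$ takes at most $N^{Cn}$ values, then $H(\sqrt nA_B\,|\,W,y_B,\hat g)\le t^{19}N^2$.*

*(d) There are sets $\mathcal G_W\subseteq\{\|x\|^2\le2\rho N\}$ with two properties. Every ball of radius $\sqrt{uN}$ with rational center meets $\mathcal G_W$ in $\nu_W$-mass at most $e^{-\kappa N/2}$. Also,*
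$$\sum_J\mathbb E'\big[|B_J|\,\mathbb I\{x\notin\mathcal G_{W_J}\}\big]=o(n).$$

*Proof.* (a) For each value of $\Pi$, the density of $(x,D,\tilde x)$ is the product of the original density of $(x,D)$, the factors in (6), and a function of $(x,\tilde x,D_{R_*})$. The samples $D_B$ appear only in their own densities and in the factors with $k\in J$. Those factors are functions of $(W,D_B)$. Both claims follow by integrating out the other variables.

(b) The mean of $\mathcal Z(t)/\mathcal Z(0)$ is the total mass obtained from this density by replacing $\varphi$ with $\varphi+tq$ on the rows of $B$. Making the replacement on all $n$ rows only increases the mass. The indicators of the values of $\Pi$ then sum to one, so the mass is at most $r(1+t)^n$. Now apply Jensen's inequality.

(c) The relative entropy of $(x,A,y)$ under $\mathbb P'$, with respect to the model with independent labels from $q$, is at most
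$$\log r+\mathbb E'\sum_\mu\log\psi(y_\mu,z_\mu)\le Cn.$$
Conditioning on the discrete variables adds at most the logarithm of their range. Hence
$$H(\sqrt nA\,|\,y,\Pi,\hat g)\le CrS\le t^{19}N^2.$$
The chain rule and convexity give the claim.

(d) Choose balls of radius $\sqrt{uN}$ with rational centers greedily, each covering new $\nu_W$-mass at least $e^{-\kappa N/2}$. At most $e^{\kappa N/2}$ balls are chosen. Let $\mathcal G_W$ be the uncovered part of $\{\|x\|^2\le2\rho N\}$.

Consider the following probe at time $j'$. It runs the algorithm up to time $j$, which takes at most $cn/2$ reads. It draws $\mu\in[n]$ uniformly and, if $J=J(\mu)\in\mathcal J$, reads $R_J$. It does not know $R_*$, so it lists the chosen centers for every possible value of $R_*$. For small $c$ there are at most $e^{\kappa N/2}$ such values.

This probe succeeds with probability at most $p_{j'}$. The sum in (d) is therefore at most $4np_{j'}/p_j+o(n)$, which is $o(n)$ by (9). ∎

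We shall also need the following consequence of (3):
$$O_B:=\sum_{\mu\in B}\log\Big(1+\frac2t\sup_z\psi(y_\mu,z)\Big)\le C|B|\log K+Ct\sum_{\mu=1}^n|y_\mu|.\tag{12}$$
By (5), $|B|\log K=o(N)$.

### 3.6 Main technical lemma

Let $s_\mu=s(y_\mu,z_\mu)$. Obtain $\hat s_\mu$ by clipping $s_\mu$ at $\pm r^{0.01}$ and rounding toward zero to $t\mathbb Z$. Then $\mathbb E'\|s-\hat s\|^2=o(n)$.

Put $d=\lceil t^2N\rceil$. For each $J$, let $\mathcal U\subseteq\mathbb R^B$ be spanned by the top $d$ eigenvectors of $\mathbb E'[\hat s_B\hat s_B^{\mathsf T}|W,D_B]$. If $|B|\le d$, take $\mathcal U=\mathbb R^B$. Let $e_B$ be the projection of $\hat s_B$ on $\mathcal U^\perp$, rounded toward zero to $t\mathbb Z^B$. Set $e_\mu=0$ when $\mu$ is not free. Then
$$\|e_B\|\le\|\hat s_B\|\le r^{0.01}|B|^{1/2},\qquad\langle e,\hat s\rangle=\|e\|^2+o(n).\tag{13}$$

Let $i\in[N]$ be uniform and independent of everything else. Define
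$$\xi_J=(A_{B_J}^{\mathsf T}e_{B_J})_i,\qquad M_J=\mathbb E'[\xi_J\,|\,i,x,W_J],\qquad\Xi=\sum_J(\xi_J-M_J),$$
$$U=(A^{\mathsf T}\hat s)_i,\qquad V=\|e\|^2/n.$$

**Lemma 4.** *Under $\mathbb P'$ the following hold.*

*(a) For every admissible $f$,*
$$\frac1n\sum_{\mu=1}^nf(y_\mu,z_\mu,\hat s_\mu-e_\mu)\le2c+o_{\mathbb P'}(1).$$

*(b) For each $J$ there is $\epsilon_J=\epsilon_J(\Pi)\ge0$, with $\mathbb E'\epsilon_J^2\le rt$, such that*
$$\mathbb E'[M_J^2|\Pi]^{1/2}\le r^{0.015}|B_J|/n+\epsilon_J.$$

*(c) Let $\Theta=\phi(x_i,\tilde x_i)\,e^{\mathrm i(\alpha\Xi+\beta U+\gamma V)}$. Uniformly over $|\phi|\le1$ and over bounded real $\alpha,\beta,\gamma$,*
$$\mathbb E'\big[\Theta\,\big(\Xi-\mathrm i(\alpha+\beta)V\big)\big]\to0.$$

#### 3.6.1 Step 1: the predictable part

We prove (a). Fix $J$ and $\varepsilon\in(0,1/2)$.

Take a finite set $\mathcal N\subset N^{-1}\mathbb Z^B$, determined by $(W,D_B)$, that approximates the ball of radius $r\sqrt n$ in $\mathcal U$ to within $t\sqrt n$. We can arrange $\log|\mathcal N|\le Cd\log K\le tn$. For $g\in\mathcal N$ put
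$$k_\mu=1+\varepsilon f(y_\mu,z_\mu,g_\mu),\qquad\mathcal Y(g)=\int_{\mathcal G_W}\prod_{\mu\in B}\big[\psi(y_\mu,z_\mu)k_\mu+t\big]\,\nu_W(dx),$$
where $z_\mu=\langle a_\mu,x\rangle$ inside the integral. Let $\hat g$ maximize $\mathcal Y$. We claim that
$$\mathbb E'\Big(\log\frac{\mathcal Y(\hat g)}{\mathcal Z(t)}\Big)_+\le Ctn.\tag{14}$$

The ratio in (14) is always at most $e^{O_B}\nu_W(\mathcal G_W)$. By (12), the event $O_B>\kappa N/8$ contributes $o(1)$. We may therefore restrict to the event
$$O_B\le\kappa N/8,\qquad\nu_W(\mathcal G_W)\ge e^{-\kappa N/8},\tag{15}$$
which is determined by $(W,y_B)$.

*Smoothing.* Keeping $\hat g$ fixed, replace $A_B$ by $\tilde A_B=\sqrt{1-t^4}\,A_B+t^2A'_B$, where $A'$ has fresh i.i.d. $\mathsf N(0,1/n)$ entries. The logarithm of each factor is Lipschitz in $z_\mu$ with constant $C(1+|y_\mu|)^C/t$. On $\mathcal G_W$ we have $\|x\|^2\le2\rho N$.

By Cauchy–Schwarz, the replacement changes $\log\mathcal Y(\hat g)$ by at most $Ctn$ in mean. The same is true of the integral with all $k_\mu$ set to $1$, and that integral was at most $\mathcal Z(t)$. It remains to compare these two integrals for $\tilde A_B$.

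*One row at a time.* Insert the factors $k_\mu$ successively. Inserting $k_\mu$ multiplies the integral by
$$1+\frac{\varepsilon\langle\psi f\rangle_\mu}{\langle\psi\rangle_\mu+t}\le1+\frac{(\langle\psi f\rangle_\mu)_+}t.\tag{16}$$
Here $\psi$ and $f$ are evaluated at $y_\mu$, $\langle\tilde a_\mu,x\rangle$ and $\hat g_\mu$. The bracket is the probability measure on $\mathcal G_W$ defined by $\nu_W$ and the current factors of the other rows. It is determined by $(W,y_B,\hat g,\tilde A_{B\setminus\mu})$. By (15), its density with respect to $\nu_W$ is at most $e^{\kappa N/4}$.

Let $P$ project on the top $d$ eigenvectors of $\langle xx^{\mathsf T}\rangle_\mu$. The remaining eigenvalues are at most $2\rho N/d$. Fix $P\tilde a_\mu$, and regard $\langle\psi f\rangle_\mu$ as a function of $\sqrt nP^\perp\tilde a_\mu$. By the eigenvalue bound, it is Lipschitz with constant $C(1+|y_\mu|)^C/\sqrt d$.

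We next bound its gaussian mean. By (8), every $x$ with $\|P^\perp x\|^2/n\ge u'/\delta$ contributes at most zero. Since $d=o(N)$ and $u'<u$, the other points of $\mathcal G_W$ are covered by $e^{o(N)}$ balls of radius $\sqrt{uN}$ with rational centers. By Lemma 3(d), they have mass at most $e^{-\kappa N/5}$ under the bracket.

Now apply (7) conditionally, followed by Cauchy–Schwarz, Lemma 1 and Lemma 3(c). On the event (15) this gives
$$\mathbb E'\sum_{\mu\in B}(\langle\psi f\rangle_\mu)_+\le C\sqrt n\,\Big(\frac{n+t^{15}N^2}d\Big)^{1/2}+o(1)\le Ct^2n.$$
Together with (16), this proves (14).

*Conclusion.* By Lemma 3(a),
$$\mathbb E'\Big[\mathbb I\{x\in\mathcal G_W\}\max_{g\in\mathcal N}\prod_{\mu\in B}k_\mu\;\Big|\;W,D_B\Big]\le\frac{|\mathcal N|\,\mathcal Y(\hat g)}{\mathcal Z(0)}.$$
Jensen's inequality for $\log(1+\cdot)$, (14) and Lemma 3(b) then yield
$$\mathbb E'\Big[\mathbb I\{x\in\mathcal G_W\}\max_{g\in\mathcal N}\Big(\sum_{\mu\in B}\log k_\mu\Big)_+\Big]\le Ctn.$$

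We have $\log k_\mu\ge\varepsilon f-\varepsilon^2$, and $\hat s_B-e_B$ lies within $2t\sqrt n$ of $\mathcal N$. Sum over $J$, using (5) and Lemma 3(d). The free rows contribute at most $\varepsilon+o_{\mathbb P'}(1)$ to the average in (a), and the other rows contribute at most $2c$. Since $\varepsilon$ is arbitrary, (a) follows. ∎

#### 3.6.2 Step 2: the conditional means

We prove (b), working conditionally on $\Pi$. Let $\iota$ be the value of $H(\sqrt nA_B|W)$ under this conditioning, and let $I$ be the value of the mutual information $I(x,e_B;D_B|W)$.

The posterior of $x$ has density at most $e^{O_B}\mathcal Z(t)/\mathcal Z(0)$ with respect to $\nu_W$. By (13), $e_B$ takes at most $K^{|B|}$ values. Hence (12) and Lemma 3 give
$$I\le C|B|\log K+I_0,\qquad\mathbb E'I_0\le Ctn,\qquad\mathbb E'\iota\le t^{19}N^2,$$
for some $I_0=I_0(\Pi)\ge0$.

Given $(W,D_B)$, draw $m=\lceil t^4N\rceil$ independent copies $(x^l,e^l)$ of $(x,e_B)$. Let $\hat A$ be the conditional mean of $A_B$ given $W$ and all the copies. By conditional independence, the copies together carry information at most $mI$ about $D_B$. So (7) gives
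$$\mathbb E'\big[\|\hat A\|_F^2\,\big|\,\Pi\big]\le2(\iota+mI)/n.$$

Let $e^l_\perp$ be the component of $e^l$ orthogonal to $e^1,\dots,e^{l-1}$. These vectors are mutually orthogonal. By Bessel's inequality and (13), some $l$ satisfies
$$\mathbb E'\big[\|\hat A^{\mathsf T}e^l_\perp\|^2\,\big|\,\Pi\big]\le\frac{2r^{0.02}|B|}n\Big(\frac\iota m+I\Big).$$

Before rounding, the conditional second moment matrix of $e^l$ has operator norm at most $r^{0.02}|B|/d$. The earlier copies span at most $m$ dimensions, and are conditionally independent of $e^l$. Therefore
$$\mathbb E'\big[\|e^l-e^l_\perp\|^2\,\big|\,W,D_B\big]\le Cr^{0.02}t^2n.$$

Finally, write
$$\mathbb E'[A_B^{\mathsf T}e^l\,|\,x^l,W]=\mathbb E'\big[\hat A^{\mathsf T}e^l_\perp+A_B^{\mathsf T}(e^l-e^l_\perp)\,\big|\,x^l,W\big].$$
Given $\Pi$, the $i$-th coordinate of the left side has the law of $M_J$. The last three displays show that $\mathbb E'[M_J^2|\Pi]$ is at most $Cr^{0.02}(\log K)(|B|/n)^2$, plus a term of mean at most $Cr^{0.02}t$. By (5), this proves (b). ∎

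#### 3.6.3 Step 3: summing the remainders

We prove (c). Write $\|\cdot\|_{L^2}$ for the norm under $\mathbb P'$, including the average over $i$. Put
$$\Phi_J=\alpha(\xi_J-M_J)+\beta(A_{B_J}^{\mathsf T}\hat s_{B_J})_i+\gamma\|e_{B_J}\|^2/n,\qquad\Delta_J=\sum_{J':\,J'\cap J\ne\emptyset}\Phi_{J'}.$$
Each $\Phi_{J'}$ is a function of $(i,x,\Pi,D_{R_{J'}})$. By (11), $\Theta e^{-\mathrm i\Delta_J}$ is therefore a function of $(i,x,\tilde x,\Pi,D_{B_J^c})$. Given these variables, $\xi_J-M_J$ has mean zero by Lemma 3(a). Hence
$$\mathbb E'[\Theta\,\Xi]=\mathbb E'\Big[\Theta\sum_J(\xi_J-M_J)(1-e^{-\mathrm i\Delta_J})\Big].\tag{17}$$
We will show that the sum in (17) equals $\mathrm i(\alpha+\beta)V+o(1)$ in $L^1$.

*Inclusion–exclusion.* For $I\in\mathcal J$ let $b_I=(-1)^{|I|+1}\sum_{J\supseteq I}\Phi_J$. Then
$$\Delta_J=\Delta_J(b):=\sum_{\emptyset\ne I\subseteq J}b_I.$$
For $v\in\{e,\hat s\}$ define $L_v:\mathbb R^n\to\mathbb R^{\mathcal J}$ by
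$$(L_vg)_I=n^{-1/2}\sum_{\mu\text{ free}:\,J(\mu)\supseteq I}v_\mu g_\mu.$$
Each index occurs in fewer than $2^h$ of these sums. Each sum runs over a union of sets $B_J$, with at most $3Tn/r$ indices in all. By (5) and (13),
$$\|L_v\|_{\rm op}\le r^{-0.48},\qquad\|L_v\|_F\le r^{0.02}.\tag{18}$$

Let $g$ be $\sqrt n$ times column $i$ of $A$, and let $\Sigma=\operatorname{diag}((-1)^{|I|+1})$. Then
$$b=\Sigma(\alpha L_e+\beta L_{\hat s})g+b',$$
where $b'$ collects the terms $M_J$ and $\|e_{B_J}\|^2/n$. Note that
$$\sum_I\Big(\sum_{J\supseteq I}|B_J|/n\Big)^2\le2^h\cdot3T/r.$$
So part (b), (13) and Minkowski's inequality conditionally on $\Pi$ give
$$\big\|\,\|b'\|\,\big\|_{L^2}\le r^{-0.47},\qquad\Big\|\sum_J|M_J|\Big\|_{L^2}\le r^{0.02}.\tag{19}$$

*Removing the dependence on $A$.* The maps $L_v$ depend on the data only through a parameter $\vartheta$, consisting of $e$, $\hat s$ and the sets $B_J$. This parameter takes at most $K^{Cn}$ values. Suppose that, for each fixed value, a function $f_\vartheta$ satisfies $\mathbb Ee^{f_\vartheta(G)}\le K$ for a standard gaussian vector $G$. Then
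$$\mathbb E'f_\vartheta(g)\le C\log K.\tag{20}$$
Indeed, the columns of $A$ are independent under $\mathbb P$. The exponential of the sum of $f_\vartheta$ over the $N$ rescaled columns thus has $\mathbb P'$-mean at most $rK^{Cn+N}$, and Jensen's inequality gives (20).

Apply (20) to small constant multiples of $\|L_vg\|_\infty^2/\|L_v\|_{\rm op}^2$ and $(\|L_vg\|-\|L_v\|_F)_+^2/\|L_v\|_{\rm op}^2$. Gaussian concentration supplies the hypothesis. With (18) and (19), we obtain $\big\|\,\|L_eg\|\,\big\|_{L^2}\le Cr^{0.02}$ and
$$\|\zeta\|_{L^2}\le r^{-0.45},\qquad\text{where }\zeta=\|b\|_\infty+(\|b\|-Cr^{0.02})_+.\tag{21}$$

*The terms $M_J$.* Since $|\Delta_J|\le2^h\zeta$, their total contribution to (17) is $o(1)$ by (19) and (21).

*The linear term.* We have $\sum_J\xi_J\Delta_J=\langle L_eg,b\rangle$. The contribution of $b'$ is $o(1)$ in $L^1$ by (19). What remains is a quadratic form in $g$. Its matrix has Frobenius norm at most $Cr^{-0.46}$, and its trace is
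$$\big(\alpha\|e\|^2+\beta\langle e,\hat s\rangle\big)/n=(\alpha+\beta)V+o(1).$$
A centered gaussian quadratic form is sub-exponential at the scale of its Frobenius norm. By (20), the linear term therefore equals $(\alpha+\beta)V+o(1)$ in $L^1$.

*The remainder.* It is left to bound
$$\mathcal R=\sum_J\xi_J\big(1-e^{-\mathrm i\Delta_J}-\mathrm i\Delta_J\big).$$
Let $f$ be a fixed $1$-Lipschitz function with $f(0)=0$. For fixed $\vartheta$ and $a>0$, the quantity
$$\frac1a\sup_{\|v\|\le a}\Big|\sum_J\xi_Jf(\Delta_J(v))\Big|$$
is $r^{0.02}$-Lipschitz in $g$. By the contraction principle, its gaussian mean is at most $C\|L_e\|_F$. Let $Y_f$ be its maximum over dyadic $a\in[1,2K]$. Then (20) gives $\|Y_f\|_{L^2}\le r^{0.03}$, and
$$\Big|\sum_J\xi_Jf(\Delta_J(v))\Big|\le2Y_f(1+\|v\|)\qquad\text{whenever }\|v\|\le K.\tag{22}$$

On the event $\zeta\le r^{-0.2}$ we have $|\Delta_J|\le r^{-0.19}$ and $\|b\|\le Cr^{0.02}$. The function $1-e^{-\mathrm iz}-\mathrm iz$ has Lipschitz constant at most $r^{-0.19}$ on $[-r^{-0.19},r^{-0.19}]$. Extend it by constants, and apply (22) to its rescaled real and imaginary parts. This event contributes at most $Cr^{-0.14}$ to $\mathbb E'|\mathcal R|$.

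The complementary event has probability at most $r^{-0.5}$ by (21). Consequently
$$\big\|(1+\|b\|)\,\mathbb I\{\zeta>r^{-0.2}\}\big\|_{L^2}\le Cr^{-0.23}.$$
On this event, bound the linear part of $\mathcal R$ by $\|L_eg\|\,\|b\|$. For the other part, reduce the coordinates of $b$ modulo $2\pi$ to $[-\pi,\pi]$. This leaves each $e^{-\mathrm i\Delta_J}$ unchanged, and makes the norm at most $\min(\|b\|,K)$. Apply (22) with $f=\sin$ and $f=1-\cos$. The contribution to $\mathbb E'|\mathcal R|$ is at most $Cr^{-0.2}$. This proves (c). ∎

### 3.7 Proof of Proposition 1

Let $x^\theta$ be $x$ with its $i$-th coordinate replaced by $\theta$. Let $\Lambda(\theta)$ be the ratio of the densities of the full data under $x^\theta$ and under $x$. The following standard expansion is checked in Appendix B.

**Lemma 5.** *Under $\mathbb P'$, the pair $(x_i,U)$ converges in law to $p_X\otimes\mathsf N(0,F(0))$. Locally uniformly in $\theta$,*
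$$\log\Lambda(\theta)=(\theta-x_i)U-\tfrac12(\theta-x_i)^2F(0)+o_{\mathbb P'}(1).$$

For fixed data, changing one coordinate of $x$ changes the probability of each value of $\tilde x$ by a factor of at most $e^{8\ell^2\lambda}$. If $\theta\sim p_X$, then $x^\theta$ has the same law as $x$. Changing measure from $x$ to $x^\theta$ therefore gives
$$\mathbb E'(\bar x_i-\tilde x_i)^2\ge e^{-8\ell^2\lambda}\int\mathbb E'\big[\Lambda(\theta)(\bar\theta-\tilde x_i)^2\big]\,p_X(d\theta).\tag{23}$$

Suppose that the proposition fails for a sequence of values $c\to0$. For each of them, choose $N$ so far along its subsequence that the errors in (10), Lemma 4(a), Lemma 4(c) and Lemma 5 tend to zero. By Lemma 2, only countably many functions $f$ are needed in Lemma 4(a). All limits below are taken along this diagonal sequence, passing to further subsequences as necessary.

*The variance of the remainder.* The empirical laws of $(y_\mu,z_\mu,\hat s_\mu-e_\mu)$ are tight. By Lemma 4(a) and the law of large numbers, their limit almost surely satisfies the hypotheses of Lemma 2. By lower semicontinuity and (13),
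$$F(0)-F(u')-o_{\mathbb P'}(1)\le V\le F(0)+o_{\mathbb P'}(1).\tag{24}$$

*Gaussianity of the remainder.* Put $\Gamma=U-\Xi$ and
$$\Theta_a=\phi(x_i,\tilde x_i)\,e^{\mathrm i(a\Xi+\beta\Gamma+\gamma V)}.$$
Lemma 4(c) says that
$$\frac d{da}\mathbb E'\Theta_a=-a\,\mathbb E'[V\Theta_a]+o(1).\tag{25}$$
Taking $\phi=1$ and $\beta=\gamma=0$ shows that $\Xi$ is tight. Let $(X,\tilde X,\Gamma,\Xi,V)$ now denote a limit in law of $(x_i,\tilde x_i,\Gamma,\Xi,V)$.

The integrated form of (25) passes to the limit. It shows that $\chi(a)=\mathbb E[e^{\mathrm ia\Xi}|X,\tilde X,\Gamma,V]$ solves $\chi'(a)=-aV\chi(a)$. Thus, conditionally on the other four variables, $\Xi\sim\mathsf N(0,V)$.

Write $\varrho=F(u')$. By (24), after enlarging the probability space we can decompose the limit of $U$ as $\Gamma_0+\Xi_0$, where $\Xi_0\sim\mathsf N(0,F(0)-\varrho)$ is independent of $(X,\tilde X,\Gamma_0)$. By Lemma 5 and characteristic functions, $\Gamma_0\sim\mathsf N(0,\varrho)$ is independent of $X$.

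*Reduction to a scalar channel.* Apply Fatou's lemma to (10) and (23), and integrate out $\Xi_0$. This gives
$$u\ge\int\mathbb E\Big[e^{(\theta-X)\Gamma_0-\varrho(\theta-X)^2/2}\,(\bar\theta-\tilde X)^2\Big]\,p_X(d\theta).$$
Let $Y_0=\Gamma_0+\varrho X$ and $d\mathbb Q=e^{-XY_0+\varrho X^2/2}\,d\mathbb P$. Then $\mathbb Q$ is a probability measure under which $Y_0\sim\mathsf N(0,\varrho)$. The right side above equals
$$\int\mathbb E_{\mathbb Q}\Big[e^{\theta Y_0-\varrho\theta^2/2}\,(\bar\theta-\tilde X)^2\Big]\,p_X(d\theta).$$

This is the risk in the following experiment. Draw $\theta\sim p_X$, observe $Y_0=\varrho\theta+\sqrt\varrho\,G$, and draw $\tilde X$ from $\mathbb Q(\cdot|Y_0)$. By (4), the risk exceeds $u$, which is a contradiction. ∎

### 3.8 Proof of Corollary 1

Since $\Psi(u)<u$ for $u>u_{\rm AMP}$, we have $u_*\le u_{\rm AMP}$. For $u>0$, the value $\Psi(u)$ is strictly decreasing in $\delta$. Hence $u_*(\delta)\ge u_{\rm AMP}(\delta')$ for every $\delta'>\delta$. The function $u_{\rm AMP}(\cdot)$ is monotone, so $u_*=u_{\rm AMP}$ outside its countable set of jumps.

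For achievability, choose a number of iterations after which the recursion $u\mapsto\Psi(u)$, started at $\rho$, is within $\varepsilon/2$ of $u_{\rm AMP}$. Approximate the corresponding posterior means by smooth compactly supported functions, accurately enough to lose at most a further $\varepsilon/2$. By [BM11, Theorem 1], the error of AMP with these Lipschitz non-linearities converges to the value given by state evolution.

One pass through the samples computes the new residual and accumulates its product with $A^{\mathsf T}$. Only $O(N)$ numbers are stored. Rounding them to $O(\log N)$ bits has a vanishing effect over a bounded number of iterations. ∎

## Appendix A. Proof of Lemma 2

Let $\pi_{y,\omega,g}$ be the law under which $y$ and $g$ are fixed, and $z$ has distribution proportional to $\varphi(y|z)\,\mathsf N(dz;\omega,u'/\delta)$. These laws depend continuously on their parameters. When $|\omega|\to\infty$ with $y$ bounded, their mass leaves every compact set, because $\varphi$ is positive and continuous.

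A tight sequence of mixtures of these laws therefore has tight mixing measures. So the set $\mathcal K$ of mixtures is convex and weakly closed.

By the Hahn–Banach theorem, each law outside $\mathcal K$ is strictly separated from it by a bounded Lipschitz function. After a shift and a rescaling, this function is admissible. The open sets $\{\pi:\int f\,d\pi>0\}$, for admissible $f$, thus cover the complement of $\mathcal K$. Take a countable subcover.

A law $\pi$ as in the lemma then belongs to $\mathcal K$. It is the marginal of a measure
$$\varphi(y|z)\,\mathsf N(dz;\omega,u'/\delta)\,m(dy,d\omega,dg)$$
with $m\ge0$. Its $(y,z)$ marginal is $\varphi(y|z)\,\mathsf N(dz;0,\rho/\delta)\,dy$. Divide by $\varphi$ and take Fourier transforms in $z$. This identifies the $(y,\omega)$ marginal of $m$ as $dy\otimes\mathsf N(0,(\rho-u')/\delta)$.

Hence $(\omega,z,y)$ follows the scalar model at $u'$, and $g$ is independent of $z$ given $(y,\omega)$. It follows that
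$$\int(s-g)^2\,d\pi\ge\mathbb E\operatorname{Var}(s\,|\,Y,\Omega)=F(0)-F(u').\qquad∎$$

## Appendix B. Proof of Lemma 5

Since $\mathbb E'\|s-\hat s\|^2=o(n)$, we may replace $U$ by $(A^{\mathsf T}s)_i$. Since $\mathbb P'\le N^{o(1)}\mathbb P$, it suffices to show that each deviation of fixed size has polynomially small probability under $\mathbb P$. Our assumptions imply $\mathbb E[s|Z]=0$ and $\mathbb E\,\partial_zs=-F(0)$.

Given $(x,z,y)$, the vector $A^{\mathsf T}s$ has the law of
$$\frac{\langle z,s\rangle}{\|x\|^2}\,x+\frac{\|s\|}{\sqrt n}\,P_x^\perp G,\qquad G\sim\mathsf N(0,I_N),$$
where $P_x^\perp$ projects on the orthogonal complement of $x$. By Chebyshev's inequality, $\langle z,s\rangle/n\to0$, $\|s\|^2/n\to F(0)$, and the empirical law of $(x_k,G_k)$ converges. In each case deviations of fixed size have probability $O(1/N)$. This proves the first claim.

By (3) and Taylor's formula,
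$$\log\Lambda(\theta)=(\theta-x_i)(A^{\mathsf T}s)_i+\frac{(\theta-x_i)^2}2\sum_\mu A_{\mu i}^2\,\partial_zs(y_\mu,z_\mu)+O_{L^1}(N^{-1/2}).$$
Given $(x,i)$, the sum has i.i.d. terms, and its conditional variance has mean $O(1/n)$. Its conditional mean tends to $-F(0)$ as $\|x\|^2/N\to\rho$ and $x_i/\|x\|\to0$. Chebyshev's and Markov's inequalities finish the proof. ∎
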